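\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{lemma}{Lemma}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{clm}[lemma]{Claim}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\allowdisplaybreaks

\title{Mixing of progressions and of all primitive\\ word patterns in $\SU(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

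\begin{document}
\maketitle

\begin{abstract}
We determine which patterns of primitive words mix in the quasirandom groups $\SU(n)$. Primitive elements $w_1,\dots,w_k$ of a free group, evaluated at independent Haar-random matrices, mix if and only if none of them is conjugate to another or to the inverse of another. In that case, for every $\delta>0$ there is $c>0$ such that, for large $n$, all sets $A_1,\dots,A_k\subset\SU(n)$ of measure at least $e^{-cn}$ satisfy
\[
\frac12\prod_{i=1}^k\mu(A_i)^{1+\delta}\le \Pr_g\big[w_i(g)\in A_i\text{ for all }i\big]\le 2\prod_{i=1}^k\mu(A_i)^{1-\delta}.
\]
This includes progressions $(x,xy,\dots,xy^{k-1})$ of every length, with $y$ in a prescribed set, and for these the threshold $e^{-cn}$ is optimal up to the value of $c$. The proof uses a heat flow in place of the repeated Cauchy--Schwarz argument that is used for three-term progressions.
\end{abstract}

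\section{Introduction}

Which patterns mix in a quasirandom group? Gowers~\cite{Gow08} called a group $D$-quasirandom when it has no non-trivial representation of dimension below $D$. He showed that, for large $D$, the triple $(x,y,xy)$ then hits three given dense sets about as often as three independent elements would. He asked whether other patterns behave in the same way, and in particular the progressions $(x,xy,xy^2)$.

For three-term progressions the answer is yes. Tao~\cite{Tao13} proved this for $\mathrm{SL}_d(\mathbb F_q)$, Peluse~\cite{Pel18} for finite simple groups, and Bhangale, Harsha and Roy~\cite{BHR22} for all finite quasirandom groups. Tao also obtained a partial result for four terms in $\mathrm{SL}_2(\mathbb F_q)$. The pattern $(y,x,yx,xy)$ was treated by Bergelson and Tao~\cite{BT14} and by Austin~\cite{Aus15}. Each of these arguments is fitted to one pattern. Tao observed that beyond three terms every use of Cauchy--Schwarz seems to make the average more complicated, and that a general theory of nonabelian patterns in two or more variables appeared to be far off.

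The basic quasirandom group of continuous type is $\SU(n)$, and here Gowers expected more: he conjectured that product-free sets have measure exponentially small in $n$. Ellis, Kindler, Lifshitz and Minzer~\cite{EKLM24} proved that $(x,y,xy)$ mixes, with small relative error, for sets of measure at least $\exp(-cn^{1/3})$, and that the exponent $1/3$ is sharp for that statement. For general words, the traces are known to be asymptotically independent under a natural non-conjugacy condition~\cite{MSS07,Rad06}, and there are estimates for the law of a single word~\cite{AGL,Char26}. These results do not count several words in arbitrary sets.

We give a general theory for $\SU(n)$, valid down to exponentially small sets. A word in the free group $\FF=\FF_r$ is \emph{primitive} if it belongs to a basis of $\FF$. Primitive words are the natural entries of a pattern, since they are exactly the words whose values are uniformly distributed in every compact group~\cite{PP15}. Call $(w_1,\dots,w_k)$ \emph{admissible} if every $w_i$ is primitive and, for $i\ne j$, the word $w_i$ is conjugate to neither $w_j$ nor $w_j^{-1}$. We write $\mu$ for Haar probability measure and $\|f\|_p=(\E|f|^p)^{1/p}$ for all $p>0$.

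\begin{thm}\label{thm:main}
Let $(w_1,\dots,w_k)$ be admissible and let $0<\delta\le 1/2$. There is $c>0$ such that, for all large $n$ and all measurable $f_1,\dots,f_k\colon\SU(n)\to[0,1]$,
\[
\prod_{i=1}^k\|f_i\|_{1-\delta}-e^{-cn}\;\le\;\E_{g\sim\SU(n)^r}\Big[\prod_{i=1}^k f_i(w_i(g))\Big]\;\le\;\prod_{i=1}^k\|f_i\|_{1+\delta}+e^{-cn}.
\]
\end{thm}

Thus conjugacy is the only obstruction to mixing.

\begin{cor}\label{cor:class}
For primitive words $w_1,\dots,w_k$ the following are equivalent.
\begin{enumerate}
\item[(a)] The tuple $(w_1,\dots,w_k)$ is admissible.
\item[(b)] As $n\to\infty$, we have $\E_g\prod_i f_i(w_i(g))-\prod_i\E f_i\to0$, uniformly over all $f_i\colon\SU(n)\to\mathbb C$ with $\|f_i\|_\infty\le1$.
\item[(c)] For every $\delta>0$ there is $c>0$ such that, for large $n$ and all $A_i\subset\SU(n)$ with $\mu(A_i)\ge e^{-cn}$,
\[
\frac12\prod_i\mu(A_i)^{1+\delta}\le\Pr_g\big[w_i(g)\in A_i\text{ for all }i\big]\le2\prod_i\mu(A_i)^{1-\delta}.
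\]
\end{enumerate}
\end{cor}

Admissible patterns include $(xu_1,\dots,xu_k)$, for any distinct words $u_i$ not involving $x$, and the family of all increasing products $x_{i_1}\cdots x_{i_m}$ of generators. They also include patterns with no translation symmetry, such as $(x,y,x^2y,xy^2,x^2yxy)$. The triple $(x,y,xy)$ is the simplest example, and by~\cite{EKLM24} it shows that the loss in (c) cannot be reduced to a factor $1+o(1)$. Our concern is with the longer patterns, which are not counted by a convolution. For progressions we get the following.

\begin{cor}\label{cor:ap}
For every $k\ge3$, the pattern $(y,x,xy,\dots,xy^{k-1})$ satisfies (b) and (c). In particular there is $c_k>0$ with the following property for large $n$. If $A_0,\dots,A_{k-1}\subset\SU(n)$ have measure at least $e^{-c_kn}$, then every $y$ outside a set of measure at most $e^{-c_kn}$ admits an $x$ with $xy^i\in A_i$ for all $i$.
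\end{cor}

The exponential threshold cannot be lowered. Fix a unit vector $e$, and put $A_0=A_1=\{x:|xe-e|<1/2\}$ and $A_2=\{x:|xe+e|<1/2\}$. These sets have measure $e^{-O(n)}$. They contain no progression, because $x_1x_0^{-1}x_1$ moves $e$ by less than $3/2$ when $x_0,x_1\in A_0$. We do not compute $c$ or the rate in (b). The proof uses derivatives, and we make no claim about finite groups.

The plan is to let all the $f_i$ diffuse and to show that the pattern count is almost monotone in time. This is the heat flow method for Young and Brascamp--Lieb inequalities~\cite{CLL04,BCCT08,BB09}. It works provided that the conditional average of $k-1$ of the functions, given the remaining word, has a small gradient. We check this separately in two kinds of directions. Directions that nearly commute with the word are handled by the strong convergence theorem of Bordenave and Collins~\cite{BC24}. The other directions come from conjugating all the words at once, and this reduces the question to \emph{pairs} of words. For a pair we use a theorem of Linnell~\cite{Lin92} to move one word while the other stays almost still, and then integrate by parts as in Malliavin calculus.

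\section{Preliminaries}

Let $G=\SU(n)$, and fix an admissible tuple with $k\ge2$. All statements are for sufficiently large $n$. The letters $C,c$ denote positive constants that may change from line to line. They may depend on the words and on fixed parameters, but not on $n$, on points of $G$, or on the functions being averaged. The point $g\in G^r$ is Haar-random, and we often write $u$ for $u(g)$. A function on $G^r$ is \emph{invariant} if it is unchanged by simultaneous conjugation.

\paragraph{Gradients:} The Lie algebra $\g=\mathfrak{su}(n)$ carries the inner product $\langle X,Y\rangle=\tr(X^*Y)$, and $\Ad_xX=xXx^{-1}$ is an isometry of it. The \emph{velocity} of a curve $x(s)$ in $G$ is $\dot xx^{-1}\in\g$. Accordingly, $\nabla f(x)\in\g$ is defined by $\langle\nabla f(x),X\rangle=\frac{d}{ds}f(e^{sX}x)|_{s=0}$. Powers of $G$ have the product metric.

\paragraph{Words and Fox derivatives:} For $\alpha=\sum\alpha_uu$ in the group ring $\R\FF$, put $\alpha^*=\sum\alpha_uu^{-1}$ and $\Ad(\alpha)=\sum\alpha_u\Ad_{u(g)}$. Let $\lambda(\alpha)$ be left multiplication by $\alpha$ on $\ell^2(\FF)$.

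Every basis of $\FF$ gives coordinates on $G^r$ that are independent and Haar distributed. The change of coordinates is $C$-bi-Lipschitz and commutes with conjugation, as one checks on Nielsen moves. Let $b$ be a basis element. The \emph{Fox derivative} $\partial_bw\in\R\FF$ of a reduced word $w$ is the sum of the prefixes of $w$ that are followed by $b$, minus the sum of those that end in $b^{-1}$. These prefixes are distinct, so $\partial_bw\neq0$ if $b^{\pm1}$ occurs in $w$. By the product rule, if each basis element $b$ has velocity $X_b$, then
\begin{equation}\label{eq:fox}
w\text{ has velocity }\sum_b\Ad(\partial_bw)X_b.
\end{equation}

For each $i$, fix a basis containing $w_i$, and let $\partial_i$ be the derivative with respect to $w_i$ in that basis. The \emph{fibre} $\{w_i=x\}$ is then a copy of $G^{r-1}$, and $\E[\,\cdot\mid w_i=x]$ is the Haar integral over it. Let $\ell\ge1$ bound the $\ell^1$ norms of all the $\partial_iw_j$.

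We shall use the following known results, for free groups of any finite rank.

\begin{prop}\label{prop:facts}
\begin{enumerate}
\item {[Curvature; \cite{AGZ10,BGL14}]} The group $G^m$ satisfies the logarithmic Sobolev inequality $\mathrm{Ent}(f^2)\le\frac4n\E|\nabla f|^2$. Every real $\Lambda$-Lipschitz function $\phi$ on it has variance at most $2\Lambda^2/n$ and satisfies
\[
\E e^{s(\phi-\E\phi)}\le e^{s^2\Lambda^2/n},\qquad \Pr[|\phi-\E\phi|>t]\le2e^{-nt^2/(4\Lambda^2)}.
\]
\item {[Traces; \cite{Voi91,CS06}]} For every word $v\ne1$, we have $\E|\tr v|^2\le C$.
\item {[Strong convergence; \cite{BC24}]} For every $\alpha\in\R\FF$, the operator norms satisfy $\E\|\Ad(\alpha)\|\to\|\lambda(\alpha)\|$ as $n\to\infty$.
\item {[No zero divisors; \cite{Lin92}]} If $0\ne\alpha\in\R\FF$, then $\lambda(\alpha)$ is injective. Applying this to $\alpha^*$, we see that $\alpha\,\R\FF$ is dense in real $\ell^2(\FF)$.
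\item {[Free sums; \cite{Haa79}]} If $v_1,\dots,v_N$ freely generate a subgroup, then $\|\lambda(\sum_lv_l)\|\le2\sqrt N$.
\end{enumerate}
\end{prop}

Items 2 and 3 are usually stated for $\mathrm U(n)$. There $\E\tr v$ is $o(n)$ and is eventually a rational function of $n$, so it is bounded. It has the same value on $\SU(n)$ once $n$ exceeds the length of $v$. The variance is bounded by item 1, since $\tr v$ is $C\sqrt n$-Lipschitz. Item 3 is strong asymptotic freeness for the representation $\bar U\otimes U$ with its fixed vector removed, and the law of this representation is the same for the two groups.

\paragraph{Typical sets:} We need to discard rare events by means of smooth cutoffs. In the next definition all objects are sequences indexed by $n$.

\begin{defn}[typical sets]
A measurable set $\Omega\subset G^r$ is \emph{typical} if it contains $\{h\le1\}$ for some smooth invariant $h\ge0$ with $|\nabla h|\le C$ and $\E h\to0$.
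\end{defn}

\begin{clm}\label{clm:typical}
\begin{enumerate}
\item Typical sets have measure at least $1-e^{-cn}$, and finite intersections of them are typical.
\item If $\phi$ is invariant and $C$-Lipschitz and $\limsup\E\phi<t$, then $\{\phi\le t\}$ is typical.
\item If $\Omega$ is typical, there is a smooth invariant $\psi\colon G^r\to[0,1]$ with $|\nabla\psi|\le C$ that equals $1$ outside $\Omega$ and vanishes on a typical set.
\end{enumerate}
\end{clm}
\begin{proof}
For item 1, use concentration, and add the functions $h$. For item 2, choose $t'$ with $\limsup\E\phi<t'<t$. The function $2(\phi-t')_+/(t-t')$ has mean tending to $0$. Smooth it with the heat kernel, for a time so short that it changes by at most $1/2$, and take the result as $h$. For item 3, compose $h$ with a fixed smooth $[0,1]$-valued function that is $0$ on $[0,1/2]$ and $1$ on $[1,\infty)$. The result vanishes on $\{2h\le1\}$.
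\end{proof}

\paragraph{Heat flow:} Suppose that we have chosen Laurent polynomials $\beta_1,\dots,\beta_k$ with real coefficients. At a point $x\in G$ put
\[
B_i=\beta_i(\Ad_x),\qquad |X|_i^2=|X|^2+|B_iX|^2.
\]
Inside an average over $g$, these are always taken at $x=w_i(g)$. The Dirichlet form
\[
\cE_i(f,f')=\E\langle\nabla f,\nabla f'\rangle+\E\langle B_i\nabla f,B_i\nabla f'\rangle
\]
has a smooth elliptic generator $\mathcal L_i$ and a symmetric Markov semigroup $P^i_t$. Since $\cE_i(f,f)\ge\E|\nabla f|^2$, it inherits the logarithmic Sobolev inequality. The Poincar\'e inequality and Gross's theorem~\cite{BGL14} therefore give
\begin{equation}\label{eq:hyper}
\|P^i_tf-\E f\|_2\le e^{-nt/2}\|f\|_2,\qquad
\|P^i_tf\|_2\le\|f\|_p\quad\text{if }p>1\text{ and }e^{nt}\ge\tfrac1{p-1}.
\end{equation}

Let $p\in[1/2,3/2]$, let the $f_i$ be smooth and positive, and let $\chi\colon G^r\to[0,1]$ be a smooth weight. At time $t\ge0$ define
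\begin{gather*}
F_i=(P^i_tf_i^p)^{1/p},\qquad \xi_i=(\nabla\log F_i)(w_i),\qquad \Pi=\prod_jF_j(w_j),\qquad \Pi_i=\prod_{j\ne i}F_j(w_j),\\
Q(t)=\E[\chi\Pi],\qquad I(t)=\sum_i\E\big[\chi\Pi\,|\xi_i|_i^2\big],\qquad D_i(x)=\E[\chi\Pi_i\mid w_i=x].
\end{gather*}

\begin{lemma}\label{lem:flow}
We have
\begin{gather}
Q'(t)=(p-1)I(t)-\sum_i\cE_i(F_i,D_i),\label{eq:Q}\\
\|F_i\|_2\le\|f_i\|_2,\qquad\int_0^\infty\|\nabla F_i\|_2^2\,dt\le\|f_i\|_2^2.\label{eq:energy}
\end{gather}
Moreover, for $X\in\g$,
\begin{equation}\label{eq:plain}
\langle X,\nabla D_i(x)\rangle=\E\Big[\chi\Pi_i\sum_{j\ne i}\langle\Ad(\partial_iw_j)X,\xi_j\rangle+\Pi_i\dot\chi\;\Big|\;w_i=x\Big],
\end{equation}
where $|\dot\chi|\le C|X||\nabla\chi|$.
\end{lemma}
\begin{proof}
The chain rule gives $\partial_tF_i=\mathcal L_iF_i+(p-1)|\nabla F_i|_i^2/F_i$. Inserting this in $Q'=\sum_i\E[D_i\,\partial_tF_i]$ gives \eqref{eq:Q}. It also gives
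\[
\tfrac d{dt}\|F_i\|_2^2=-2(2-p)\,\cE_i(F_i,F_i)\le-\|\nabla F_i\|_2^2,
\]
which implies \eqref{eq:energy}. For \eqref{eq:plain}, move $w_i$ with velocity $X$, keep the rest of its basis fixed, and use \eqref{eq:fox}.
\end{proof}

Call a Laurent polynomial $\beta$ \emph{$\varepsilon$-large} if $\int_\T(1+|\beta|^2)^{-1}<\varepsilon^2$, where the unit circle $\T$ has its probability measure. Such a choice controls the main term of \eqref{eq:plain}. The next lemma is the step that fails for conjugate words.

\begin{lemma}\label{lem:thin}
If all the $\beta_i$ are $\varepsilon$-large, then on a typical set
\[
|\langle\Ad(\partial_iw_j)X,Y\rangle|\le2\ell\varepsilon\,|X|_i|Y|_j\qquad\text{for all }i\ne j\text{ and all }X,Y\in\g.
\]
\end{lemma}
\begin{proof}
Put $\phi_i=(1+|\beta_i|^2)^{-1/2}$ on $\T$. Then $0\le\phi_i\le1$ and $\|\phi_i\|_2<\varepsilon$, and $|X|_i=|\phi_i(\Ad_{w_i})^{-1}X|$. It suffices to show, for each fixed word $u$, that
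\begin{equation}\label{eq:thin}
\|\phi_j(\Ad_{w_j})\Ad_u\,\phi_i(\Ad_{w_i})\|=\|\phi_j(\Ad_s)\phi_i(\Ad_t)\|\le2\varepsilon
\end{equation}
on a typical set, where $s=w_j$ and $t=uw_iu^{-1}$.

Commuting primitive elements are equal or mutually inverse. So $s$ and $t$ do not commute, and they freely generate a subgroup. As a representation of this subgroup, $\ell^2(\FF)$ is a multiple of $\ell^2(\langle s,t\rangle)$. In the latter space, let $P$ project onto the words that begin with $s^{\pm1}$. A vector in the range of $1-P$ has orthogonal translates under the powers of $s$. A vector in the range of $P$ has orthogonal translates under the powers of $t$. Hence
\[
\|\phi_j(\lambda(s))\phi_i(\lambda(t))\|\le\|\phi_j(\lambda(s))(1-P)\|+\|P\phi_i(\lambda(t))\|\le\|\phi_j\|_2+\|\phi_i\|_2<2\varepsilon.
\]
Since $\phi_i$ and $\phi_j$ are real and even, they are uniform limits of real Laurent polynomials. For fixed $\alpha\in\R\FF$, the function $\|\Ad(\alpha)\|$ is invariant and $C$-Lipschitz. Thus \eqref{eq:thin} follows from strong convergence and Claim~\ref{clm:typical}.
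\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We first treat two words at a time. The following lemma moves $w_i$ in a prescribed direction and compensates inside the fibre, so that $w_j$ hardly moves.

\begin{lemma}\label{lem:lift}
Let $i\ne j$ and $\varepsilon>0$. There are a typical set $\Omega$ and an $\varepsilon$-large real Laurent polynomial $\beta$, with $\beta(z)=\beta(1/z)$, such that the following holds. For every $x\in G$ and every unit vector $Z\in\g$, there is a smooth vector field $Y$ on the fibre $\{w_i=x\}$ for which
\begin{enumerate}
\item $|Y|\le C$, $|V|\le C$ and $|\dv Y|\le Cn^2$ on the whole fibre;
\item $\Pr\big[\,g\in\Omega\text{ and }(|V|>\varepsilon\text{ or }|\dv Y|>C\sqrt n)\;\big|\;w_i=x\big]\le e^{-cn}$.
\end{enumerate}
Here $V$ is the velocity of $w_j$ when $w_i$ has velocity $\beta(\Ad_x)Z$ and the other coordinates move along $Y$.
\end{lemma}
\begin{proof}
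Write the basis containing $w_i$ as $(a,y)$, where $a=w_i$ and $y$ is the tuple of remaining letters. Since $w_j\notin\langle a\rangle$, some letter $b$ of $y$ has $\partial_bw_j\ne0$. By Proposition~\ref{prop:facts}(4), there is $\tau\in\R\FF$ such that
\[
\rho:=\partial_aw_j+(\partial_bw_j)\tau\quad\text{satisfies}\quad\|\rho\|_{\ell^2}^2\le\varepsilon^4/10.
\]
Write $\rho^*\rho=m(a)+\alpha$, where $m$ is a Laurent polynomial and $\alpha$ is supported outside $\langle a\rangle$. If $\rho=\sum_tt\rho_t(a)$, with $t$ running over coset representatives, then $m=\sum_t|\rho_t|^2$ on $\T$. So $m$ is even and non-negative, and $\int m\le\varepsilon^4/10$. By uniform approximation, choose an even real $\beta$ with
\[
\frac{\varepsilon^2}{3(m+\varepsilon^4/10)}\le\beta^2\le\frac{\varepsilon^2}{2(m+\varepsilon^4/10)}\qquad\text{on }\T.
\]
Then $\int\beta^{-2}<\varepsilon^2$, so $\beta$ is $\varepsilon$-large, and $m\beta^2\le\varepsilon^2/2$. Put $X=\beta(\Ad_x)Z$. Let $Y$ move only the coordinate $b$, with velocity $\Ad(\tau)X$. By \eqref{eq:fox} we have $V=\Ad(\rho)X$, and $X$, $Y$ and $V$ are bounded by $C$.

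\medskip\noindent\emph{The velocity.} We have
\begin{equation}\label{eq:V}
|V|^2=\langle m(\Ad_x)X,X\rangle+\langle\Ad(\alpha)X,X\rangle\le\varepsilon^2/2+\langle\Ad(\alpha)X,X\rangle.
\end{equation}
We claim that $\E\big\|\E[\Ad_u\mid a]\big\|\to0$ for every $u\notin\langle a\rangle$. Removing powers of $a$ from the two ends does not change this norm. So we may assume that $u$ begins and ends with letters of $y$ or their inverses, and then every non-zero power of $u$ does too. Take $N$ new copies $y^1,\dots,y^N$ of the tuple $y$. There is no cancellation between powers of different words $u(a,y^l)$, so these words freely generate a subgroup. By Jensen's inequality and Proposition~\ref{prop:facts}(3) and (5),
\[
\limsup_{n\to\infty}\E\big\|\E[\Ad_u\mid a]\big\|\le\limsup_{n\to\infty}\E\Big\|\frac1N\sum_{l=1}^N\Ad_{u(a,y^l)}\Big\|\le\frac2{\sqrt N}.
\]
Since $N$ is arbitrary, the claim follows.

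The function $\|\E[\Ad(\alpha)\mid a]\|$ is invariant and $C$-Lipschitz, and its mean tends to $0$. So we may require it to be at most $\varepsilon^2/(4\|\beta\|_\infty^2)$ on $\Omega$. On any fibre that meets $\Omega$, the last term of \eqref{eq:V} is then a $C$-Lipschitz function with mean at most $\varepsilon^2/4$. Concentration on the fibre gives $|V|\le\varepsilon$ outside a set of measure $e^{-cn}$.

\medskip\noindent\emph{The divergence.} By linearity, it is enough to treat $Y=\Ad_uX$ for a single reduced word $u$. If $b$ has velocity $W$, then $Y$ has derivative $[\Ad(\partial_bu)W,Y]$. Thus $\dv Y=-\tr_\g(\ad_Y\circ\Ad(\partial_bu))$. Differentiating the identity $\tr_\g\Ad_v=|\tr v|^2-1$ gives
\[
\tr_\g(\ad_Y\circ\Ad_v)=2\operatorname{Re}\big(\tr(Yv)\,\overline{\tr v}\big),
\]
which is zero when $v=1$. Hence
\begin{equation}\label{eq:div}
|\dv Y|\le2\sum_v|\tr v|\cdot|\tr(Xu^{-1}vu)|,
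\end{equation}
where $v\ne1$ runs over the support of $\partial_bu$. This completes item 1.

For each such $v$, the word $v'=u^{-1}vu$ lies outside $\langle a\rangle$. To see this, write $u=vu_2$ without cancellation, where $v$ ends in $b^{-1}$ or $u_2$ begins with $b$. If $v'=a^d$, then $vu_2=u_2a^d$. Counting the letters other than $a^{\pm1}$ shows that $v\in\langle a\rangle$, so $u_2$ begins with $b$. But then $vu_2$ and $u_2a^d$ have different first letters.

It follows that $v'(a,y^1)^{-1}v'(a,y^2)\neq1$. By Proposition~\ref{prop:facts}(2),
\[
\E\big\|\E[v'\mid a]\big\|_{\mathrm{HS}}^2=\E\tr\big(v'(a,y^1)^{-1}v'(a,y^2)\big)\le C.
\]
The functions $\|\E[v'\mid a]\|_{\mathrm{HS}}$ and $|\tr v|/\sqrt n$ are invariant and $C$-Lipschitz, and they have bounded means. So we may require both to be at most $C$ on $\Omega$. On any fibre that meets $\Omega$, the function $\tr(Xv')$ is then $C$-Lipschitz with bounded mean. It is therefore bounded outside a set of measure $e^{-cn}$. With \eqref{eq:div}, this proves item 2.
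\end{proof}

We deduce that any two of the words are close to independent. It will matter that the error term below is a multiple of the $L^2$ norms, since we shall integrate it over all times.

\begin{prop}\label{prop:pair}
Let $i\ne j$ and $0<\theta\le1/4$. There is a typical set $\Omega$ such that, for every sufficiently small fixed $\gamma>0$ and all non-negative $f_i,f_j\in L^2(G)$,
\[
\E\big[\one_\Omega\, f_i(w_i)f_j(w_j)\big]\le e^{\theta\gamma n}\|f_i\|_1\|f_j\|_1+e^{-\gamma n/2}\|f_i\|_2\|f_j\|_2.
\]
\end{prop}
\begin{proof}
We may assume that $k=2$ and that $f_1,f_2$ are smooth and positive. Put $p=1+(2\ell+2)\varepsilon$, with $\varepsilon>0$ so small that $\sigma:=2(1-p^{-2})\le\theta/2$. Apply Lemma~\ref{lem:lift} in both orders to obtain $\beta_1$ and $\beta_2$. Let $\Omega_0$ be the intersection of the two resulting typical sets with that of Lemma~\ref{lem:thin}. Take $\psi$ from Claim~\ref{clm:typical}(3) for $\Omega_0$, and put $\Omega=\{\psi=0\}$. Run the flow with the weight $\chi=e^{-\gamma n\psi}$. In this proof the constants $C,c$ do not depend on $\gamma$. We have
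\[
\chi=1\text{ on }\Omega,\qquad\chi=e^{-\gamma n}\text{ outside }\Omega_0,\qquad|\nabla\chi|\le C\gamma n\chi.
\]

Let $\{i,j\}=\{1,2\}$, and put
\[
J=\E\big[\chi\Pi|\xi_1|_1|\xi_2|_2\big],\qquad
R_i=n^2e^{-\gamma n}\|\nabla F_i\|_2\big(\|\nabla F_j\|_2+\|F_j\|_2\big).
\]
Apply \eqref{eq:plain} with $X=\nabla F_i(x)$. Using Lemma~\ref{lem:thin} on $\Omega_0$, and the smallness of $\chi$ elsewhere, we get
\begin{equation}\label{eq:pair1}
|\E\langle\nabla F_i,\nabla D_i\rangle|\le2\ell\varepsilon J+C\gamma n\,\E\big[\chi\Pi|\xi_i|_i\big]+CR_i.
\end{equation}

For the other half of $\cE_i$, fix $x$ and a unit vector $Z$, and take $Y$ and $V$ from Lemma~\ref{lem:lift}. The integral of $\dv(\chi\Pi_iY)$ over the fibre is zero. Adding it to the derivative of $D_i$ gives
\[
\langle B_iZ,\nabla D_i(x)\rangle=\E\big[\chi\Pi_i\langle V,\xi_j\rangle+\Pi_i(\dot\chi+\chi\dv Y)\;\big|\;w_i=x\big],
\]
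where $|\dot\chi|\le C\gamma n\chi$. We split the fibre into three parts.
\begin{itemize}
\item On $\Omega_0$, away from the exceptional event of Lemma~\ref{lem:lift}, the integrand is at most $\chi\Pi_i(\varepsilon|\xi_j|+C\gamma n)$ in absolute value, because $\sqrt n\le\gamma n$.
\item On the exceptional event, which has measure at most $e^{-cn}$, it is at most $Cn^2(|\nabla F_j|+F_j)(w_j)$.
\item Outside $\Omega_0$, it is at most $Cn^2e^{-\gamma n}(|\nabla F_j|+F_j)(w_j)$.
\end{itemize}
If $\gamma\le c/2$, then by Cauchy--Schwarz the last two parts contribute at most
\[
Cn^2e^{-\gamma n}\,\E\big[(|\nabla F_j|+F_j)^2(w_j)\mid w_i=x\big]^{1/2}.
\]
Take $Z$ in the direction of $B_i\nabla F_i(x)$, multiply by $|B_i\nabla F_i(x)|$, and average over $x$. As $B_i$ is symmetric, we obtain
\begin{equation}\label{eq:pair2}
|\E\langle B_i\nabla F_i,B_i\nabla D_i\rangle|\le\varepsilon J+C\gamma n\,\E\big[\chi\Pi|\xi_i|_i\big]+CR_i.
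\end{equation}

Now $2J\le I$, and $C\gamma n|\xi_i|_i\le\varepsilon|\xi_i|_i^2+C'\gamma^2n^2$. So \eqref{eq:Q}, \eqref{eq:pair1}, \eqref{eq:pair2} and the choice of $p$ give
\[
Q'\ge-C\gamma^2n^2Q-C(R_1+R_2).
\]
Write $S_q=\|f_1\|_q\|f_2\|_q$, and integrate up to the time $T=\frac1n\log\frac1{p-1}\le1$. By Gronwall's inequality and \eqref{eq:energy},
\[
Q(0)\le e^{C\gamma^2n}\big(Q(T)+Cn^2e^{-\gamma n}S_2\big).
\]
At time $T$, \eqref{eq:hyper} gives $\|F_i\|_2\le\|P_T^if_i^p\|_2^{1/p}\le\|f_i\|_{p^2}$. Therefore
\begin{align*}
Q(T)&\le S_{p^2}\tag*{(By Cauchy--Schwarz)}\\
&\le S_1^{1-\sigma}S_2^{\sigma}\tag*{(By H\"older's inequality)}\\
&\le e^{\sigma\gamma n}S_1+e^{-(1-\sigma)\gamma n}S_2.\tag*{(By the AM--GM inequality)}
\end{align*}
Once $C\gamma\le\theta/2$, we get $Q(0)\le e^{\theta\gamma n}S_1+Cn^2e^{-(1-\theta)\gamma n}S_2$. Since $\chi\ge\one_\Omega$, the proposition follows.
\end{proof}

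The next proposition takes us from pairs to all $k$ words. It says that a vector obtained by averaging vector-valued functions of the other words over the fibre $\{w_i=x\}$ is almost orthogonal to its own conjugates by powers of $x$. The weights $\omega_j$ are arbitrary, so they can absorb all the remaining factors of the pattern.

\begin{prop}\label{prop:vector}
Fix $i$, an integer $H\ge1$, and $0<\kappa\le1$. There is a typical set $\Omega$ with the following property. For $j\ne i$, let $\zeta_j\in L^2(G;\g)$ and let $0\le\omega_j\le\one_\Omega$ be measurable functions on $G^r$. Put
\[
z(x)=\sum_{j\ne i}\E[\omega_j\zeta_j(w_j)\mid w_i=x],\qquad M(x)=\sum_{j\ne i}\E\big[\omega_j|\zeta_j(w_j)|\;\big|\;w_i=x\big].
\]
Then there is a function $R\ge0$ with $\|R\|_2\le e^{-cn}\sum_j\|\zeta_j\|_2$ such that
\[
|\langle z(x),\Ad_x^mz(x)\rangle|\le\kappa M(x)^2+R(x)^2\qquad(1\le m\le H).
\]
\end{prop}
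\begin{proof}
Let $\Omega$ be the intersection over $j$ of the sets from Proposition~\ref{prop:pair}, with $\theta=\kappa/16$. For a small $\gamma$ to be chosen, put
\[
L=e^{\theta\gamma n},\qquad\eta=e^{-\gamma n/2},\qquad s=\gamma n/4,\qquad T_jf(x)=\E[\one_\Omega f(w_j)\mid w_i=x].
\]
For $f\ge0$, apply Proposition~\ref{prop:pair} to the functions $(T_jf-L\,\E f)_+$ and $f$. This gives
\begin{equation}\label{eq:dominate}
\|(T_jf-L\,\E f)_+\|_2\le\eta\|f\|_2.
\end{equation}

Write $\zeta_j=|\zeta_j|U_j$, where $U_j$ is a field of unit vectors. Choose $x$ at random, and then choose $g,g'$ independently in the fibre $\{w_i=x\}$. For $j,l\ne i$ and $1\le m\le H$, set
\begin{align*}
W_{jl}&=\one_\Omega(g)\one_\Omega(g')\,|\zeta_j(w_j(g))|\,|\zeta_l(w_l(g'))|,\\
\Theta_{jlm}&=\langle U_j(w_j(g)),\Ad_x^mU_l(w_l(g'))\rangle.
\end{align*}
Expanding $\langle z,\Ad_x^mz\rangle$ shows that the required pointwise bound holds with
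\[
R(x)^2=\sum_{j,l,m}\E\big[W_{jl}\one_{|\Theta_{jlm}|>\kappa}\;\big|\;x\big].
\]
It remains to bound the mean of each term.

We use the standard Gaussian factorization of the exponential kernel. Let $\Gamma$ be a standard Gaussian vector in $\g$, and put $e_U(\Gamma)=\exp(\sqrt s\langle U,\Gamma\rangle-s/2)$. For unit vectors $U,U'$ we have $\E[e_Ue_{U'}]=e^{s\langle U,U'\rangle}$. Define non-negative functions on $G$ by $\Phi_{j,\Gamma}(y)=|\zeta_j(y)|\,e_{U_j(y)}(\Gamma)$. Then $\E_\Gamma\|\Phi_{j,\Gamma}\|_2^2=e^s\|\zeta_j\|_2^2$, and
\[
\E\big[W_{jl}e^{\pm s\Theta_{jlm}}\big]=\E_{x,\Gamma}\big[T_j\Phi_{j,\Gamma}(x)\cdot T_l\Phi_{l,\Gamma'}(x)\big],\qquad\Gamma'=\pm\Ad_x^{-m}\Gamma.
\]
The pair $(x,\Gamma')$ has the same law as $(x,\Gamma)$. By \eqref{eq:dominate}, the function $T_j\Phi_{j,\Gamma}(x)$ is at most $L\,\E_y\Phi_{j,\Gamma}(y)$ plus a non-negative remainder. In $L^2(x,\Gamma)$, these two terms have norms at most $Le^{s/2}\|\zeta_j\|_2$ and $\eta e^{s/2}\|\zeta_j\|_2$. The same holds for the second factor. Multiplying out gives
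\begin{multline*}
\E\big[W_{jl}e^{\pm s\Theta_{jlm}}\big]\le L^2\,\E_{x,y,y'}\Big[|\zeta_j(y)||\zeta_l(y')|\,e^{\pm s\langle U_j(y),\Ad_x^mU_l(y')\rangle}\Big]\\
+3L\eta e^s\|\zeta_j\|_2\|\zeta_l\|_2,
\end{multline*}
where $x,y,y'$ are now independent. Note that $L\eta e^s\le1$.

For fixed unit vectors $U,U'$, the function $\langle U,\Ad_x^mU'\rangle$ is $2H$-Lipschitz in $x$. Its mean is $O(n^{-2})$, because Schur's lemma shows that $\E\Ad_x^m$ is the scalar $(\E|\tr x^m|^2-1)/(n^2-1)$. By Proposition~\ref{prop:facts}(1), the average over $x$ of the exponential is at most $2e^{H^2\gamma^2n/4}$. Markov's inequality now gives
\[
\E\big[W_{jl}\one_{|\Theta_{jlm}|>\kappa}\big]\le10\exp\Big(-\frac{\kappa\gamma n}4+\frac{\kappa\gamma n}8+\frac{H^2\gamma^2n}4\Big)\|\zeta_j\|_2\|\zeta_l\|_2.
\]
Any sufficiently small $\gamma\le\kappa/(4H^2)$ completes the proof.
\end{proof}

We now run the flow on all $k$ functions, making it much faster along conjugacy classes than across them.

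\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $k=1$ follows from Jensen's inequality. Let $k\ge2$. Since every $w_i$ is Haar distributed, we may assume by approximation that the $f_i$ are smooth with values in $(0,1]$.

Put $\varepsilon=\delta/(k(2\ell+2))$. Choose $K$ so large that $\beta(z)=K(1-z^{-1})$ is $\varepsilon$-large, and take $\beta_i=\beta$ for all $i$. Thus $B_i=B:=K(1-\Ad_x^{-1})$. Next choose an integer $H$ with $2K\ell/\sqrt H\le\varepsilon$, and put $\kappa=\varepsilon^2/H$. Let $\Omega$ be the intersection of the typical sets from Lemma~\ref{lem:thin} and from Proposition~\ref{prop:vector}, for all $i$. Take $\psi$ from Claim~\ref{clm:typical}(3), and run the flow with $p=1\pm\delta$ and $\chi=1-\psi$. Then $\chi$ is invariant, $0<F_i\le1$, and
\[
\chi\le\one_\Omega,\qquad\E[1-\chi]\le e^{-cn},\qquad\|\nabla\chi\|_2\le e^{-cn}.
\]

Fix $i$, and put
\[
S(x)=\sum_{j\ne i}\E\big[\chi\Pi_i|\xi_j|_j\;\big|\;w_i=x\big],\qquad J_i=\sum_{j\ne i}\E\big[\chi\Pi|\xi_i|_i|\xi_j|_j\big].
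\]
From \eqref{eq:plain} and Lemma~\ref{lem:thin} we get
\begin{align}
|\E\langle\nabla F_i,\nabla D_i\rangle|&\le2\ell\varepsilon J_i+e^{-cn}\|\nabla F_i\|_2,\label{eq:main1}\\
|\nabla D_i(x)|&\le\ell S(x)+C\,\E\big[|\nabla\chi|\;\big|\;w_i=x\big].\label{eq:crude}
\end{align}

We next bound $z(x):=B\nabla D_i(x)$. For every smooth $f$,
\[
\langle B\nabla f(x),X\rangle=K\,\tfrac d{ds}f(e^{sX}xe^{-sX})\big|_{s=0}.
\]
Since $\chi$ and Haar measure are invariant, for $v\in G$ we have
\[
D_i(vxv^{-1})=\E\Big[\chi\prod_{j\ne i}F_j(vw_jv^{-1})\;\Big|\;w_i=x\Big].
\]
Differentiating at $v=1$ shows that $z$ has the form required in Proposition~\ref{prop:vector}, with
\[
\zeta_j=B\nabla F_j,\qquad\omega_j=\chi\prod_{l\ne i,j}F_l(w_l),\qquad M\le S.
\]
So the conjugates of $z$ by powers of $x$ are almost orthogonal. On the other hand, their sum telescopes:
\[
\sum_{m=0}^{H-1}\Ad_x^{-m}z=K(1-\Ad_x^{-H})\nabla D_i.
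\]
Taking squared norms gives $H|z|^2-H^2(\kappa S^2+R^2)\le4K^2|\nabla D_i|^2$. Hence
\begin{align*}
|z|&\le\sqrt{H\kappa}\,S+\frac{2K}{\sqrt H}|\nabla D_i|+\sqrt H\,R\\
&\le2\varepsilon S+R',\tag*{(By \eqref{eq:crude} and the choice of $H,\kappa$)}
\end{align*}
where $\|R'\|_2\le e^{-cn}(1+\sum_j\|\nabla F_j\|_2)$. Multiplying by $|B\nabla F_i|$ and averaging, we obtain
\begin{equation}\label{eq:main2}
|\E\langle B\nabla F_i,B\nabla D_i\rangle|\le2\varepsilon J_i+e^{-cn}\Big(1+\sum_j\|\nabla F_j\|_2^2\Big).
\end{equation}

Add \eqref{eq:main1} and \eqref{eq:main2}, and sum over $i$. Since $\sum_iJ_i\le kI$, equation \eqref{eq:Q} gives
\[
|Q'(t)-(p-1)I(t)|\le\delta I(t)+e^{-cn}\Big(1+\sum_j\|\nabla F_j\|_2^2\Big).
\]
By \eqref{eq:energy}, the last term has integral at most $(k+1)e^{-cn}$ over $0\le t\le1$. After decreasing $c$, we conclude that
\[
Q(0)\le Q(1)+e^{-cn}\quad\text{if }p=1+\delta,\qquad Q(0)\ge Q(1)-e^{-cn}\quad\text{if }p=1-\delta.
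\]

Finally, $Q(0)$ is within $e^{-cn}$ of $\E\prod_if_i(w_i)$. For $u,v\in[0,1]$ we have $|u^{1/p}-v^{1/p}|\le2|u-v|^{2/3}$. So by \eqref{eq:hyper}, at time $1$ the function $F_i$ is within $2e^{-n/3}$ of the constant $\|f_i\|_p$ in $L^1$. Therefore $Q(1)$ is within $e^{-cn}$ of $\prod_i\|f_i\|_p$, and both inequalities follow.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:class} and~\ref{cor:ap}]
Assume (a). For $0\le f\le1$ we have
\[
(\E f)^{1/(1-\delta)}\le\|f\|_{1-\delta}\le\|f\|_{1+\delta}\le(\E f)^{1/(1+\delta)}.
\]
Letting $n\to\infty$ and then $\delta\to0$ in Theorem~\ref{thm:main} gives (b) for such functions, and multilinearity gives it in general. For (c), apply the theorem to indicator functions with a smaller $\delta$. Then take the constant $c$ in (c) so small that the error is at most half of each main term.

If (a) fails, then $\operatorname{Re}\tr w_i=\operatorname{Re}\tr w_j$ for some $i\ne j$. Let $A_i$ and $A_j$ be the sets where $\operatorname{Re}\tr$ is above and below its median, and let the other sets be $G$. Then $A_i$ and $A_j$ have measure $1/2$ and the pattern never occurs, so (b) and (c) both fail.

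The words $y,x,xy,\dots,xy^{k-1}$ are primitive. Their images in $\mathbb Z^2$ are distinct up to sign, so they form an admissible tuple. Let $E$ be the set of $y$ for which $\{x:xy^i\in A_i\text{ for all }i\}$ is null. If $\mu(E)\ge e^{-c_kn}$, then the sets $E,A_0,\dots,A_{k-1}$ would contradict (c).
\end{proof}

\end{document}
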